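\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\pa{\partial}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Id{Id}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A lower mass bound for Maass forms via resolvent gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every hyperbolic surface of finite area has a compact subset carrying a fixed proportion of the $L^2$ mass of every Maass cusp form. No arithmetic assumption is made. The proof glues a long range parametrix to a one dimensional model high in the cusps, and gives a resonance free strip for a damped Laplacian. We also obtain mass bounds for quasimodes, resonant states and Eisenstein series.
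\end{abstract}
\maketitle

\section{Introduction}

This paper uses a gluing construction for resolvents to rule out total escape of mass for eigenfunctions on hyperbolic surfaces with cusps. The result is the following.

\begin{thm}\label{t:intro}
Let $X=\Gamma\backslash\HH$ be a noncompact hyperbolic surface of finite area, possibly with cone points, and let $\Delta\ge0$ be its Laplacian. There are a compact set $K\subset X$ and a constant $C$ such that every eigenfunction $u\in L^2(X)$ of $\Delta$ obeys
\begin{equation}\label{e:mass}
\|u\|_{L^2(X)}\le C\|u\|_{L^2(K)}.
\end{equation}
Moreover, if $t\ge C$ and $u\in H^2(X)$ is supported in $\{y\le t^2\}$, then
\begin{equation}\label{e:control}
\|u\|_{L^2(X)}\le C\|u\|_{L^2(K)}+C\,\frac{\log t}{t}\,\big\|(\Delta-\tfrac14-t^2)u\big\|_{L^2(X)}.
\end{equation}
\end{thm}

Here $y$ is the \emph{height function}. Each cusp contains an embedded region $\{x+iy: x\in\R/\mathbb Z,\ y>1\}$, which defines $y$ there, and we put $y=1$ on the rest of $X$. The logarithm in \eqref{e:control} cannot be improved. See \S\ref{s:apps} for this, and for a version of \eqref{e:mass} which covers resonant states. That version has content even on surfaces with few cusp forms, which are expected to be generic \cite{PS}.

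The quantum unique ergodicity conjecture of Rudnick--Sarnak \cite{RS} predicts that the probability measures $|u|^2\,d\mathrm{vol}$ equidistribute as the eigenvalue grows. On a noncompact surface one must first know that their weak limits are not zero. For Hecke--Maass forms on the modular surface, Lindenstrauss \cite{Li} showed that each limit is a multiple of the area, and Soundararajan \cite{So} showed, using the multiplicativity of Fourier coefficients, that no mass is lost. For general lattices there are averaged results, beginning with Zelditch \cite{Ze}, and there are results on Eisenstein series away from the critical line \cite{Dy}. To our knowledge it has been open whether a sequence of cusp forms can converge weakly to zero in the absence of Hecke symmetry. Theorem \ref{t:intro} shows that it cannot. It applies, for example, to the odd forms on nonarithmetic Hecke triangle groups, to noncongruence subgroups, and to arbitrary vectors in the eigenspaces of the modular surface. We do not show that \emph{no} mass escapes, and our constant is not explicit.

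On compact surfaces, Dyatlov--Jin \cite{DJ} proved the analogue of \eqref{e:control} with $K$ any nonempty open set. Before that, Anantharaman \cite{An} and Anantharaman--Nonnenmacher \cite{AN} proved that semiclassical measures have positive entropy, and in fact entropy at least $1/2$. This number shows that our problem is a borderline one, since invariant measures of entropy $1/2$ can escape completely, while those of entropy bounded away from $1/2$ from above cannot \cite{EKP}. In concrete terms, an excursion which winds $n$ times around a cusp lasts for time about $2\log n$ and contributes an amplitude $1/n$. The sum of these amplitudes just fails to converge. So the pressure condition of \cite{NZ,Sc} just fails, however strongly one damps the compact part.

We construct the resolvent of the damped operator by the method of Datchev--Vasy \cite{DV}. They join two model resolvents by a partition of unity. The resulting errors are not small, but a short iteration removes them, because a wave that has gone out to a convex end does not come back. A cusp is far from convex: almost every geodesic which enters it returns. The key point is that it acts as a convex end above height $t$, where only the zeroth Fourier mode propagates at frequency $t$. We therefore glue at the moving height $t^2$. Gluing with cusps was used earlier by Datchev \cite{Da}, in a nontrapping setting.

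All the trapping lies below the interface, where our model is a parametrix in the style of B\'erard \cite{Be}, of range a large multiple of $\log t$. Its error is a sum over geodesics of critical size, in which we must find cancellation. For long excursions this comes from van der Corput's estimates. For short ones it comes from Bourgain's sum-product theorem \cite{Bo}, in the form due to Orponen--de Saxc\'e--Shmerkin \cite{OSS}. Here we adapt an idea of Bourgain--Dyatlov \cite{BD}, who used that theorem to pass the pressure bound on convex cocompact surfaces; see \cite{CD} for recent work on the critical case in that setting. Finally, a harmonic measure argument in the damping parameter turns the resolvent estimate into a mass bound with no logarithmic loss. It takes the place of the counting of words in \cite{An,DJ}.

The resolvent estimate is stated in \S\ref{s:main} and reduced to three lemmas in \S\ref{s:proof}. The lemma about the interface is proved in \S\ref{s:inf}, and the two about geodesics in \S\ref{s:trap}. In \S\ref{s:apps} we deduce Theorem \ref{t:intro} and its corollaries.

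\section{Main theorem}\label{s:main}

It is enough to prove \eqref{e:control} on a finite cover, so until \S\ref{s:apps} we take $\Gamma$ torsion free. Write
\[
h=1/t,\qquad T=\log t.
\]
Let $W\in C_0^\infty(X;[0,1])$, also regarded as a function on $\HH$. For $\kappa>0$ put
\[
P=\Delta-\tfrac14-2i\kappa tW,\qquad R(\lambda)=(P-\lambda^2)^{-1},\qquad \re\lambda>0,\ \im\lambda>0.
\]

\begin{thm}\label{t:main}
There is a compact set $K_0\subset X$ with the following property. If $W=1$ on $K_0$, then there are $\beta\in(0,1/4)$ and $\kappa_0,h_0,C>0$ such that for $\kappa\in[\kappa_0,2\kappa_0]$ and $h<h_0$ the operator $1_{y\le t^2}R(\lambda)1_{y\le t^2}$ continues holomorphically to
\begin{equation}\label{e:box}
|\re\lambda-t|\le2,\qquad|\im\lambda|\le\beta,
\end{equation}
and there
\[
\|1_{y\le t^2}R(\lambda)1_{y\le t^2}\|_{L^2\to L^2}\le Ch^{-1}.
\]
\end{thm}

\begin{rem}
The parameter $\beta$ is chosen after all the other exponents in the proof, and then $\kappa_0$ is chosen in terms of $\beta$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on both, but not on $h$, $\lambda$ or $\kappa$. We write $A\lessapprox B$ if $A\lesssim h^{-C\beta}B$ with $C$ independent of $\beta$ and $\kappa_0$. Thus $T\lessapprox1$, and $e^{\beta d}\lessapprox1$ when $d$ is at most a fixed multiple of $T$.
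\end{rem}

For $z,z'\in\HH$, let $d=d(z,z')$ be their distance and let $D=D(z,z')$ be the integral of $W$ over the geodesic segment joining them. Put
\[
\mu(z,z')=e^{-d/2-\kappa D},\qquad S(z,z')=(i\lambda-\tfrac12)d-\kappa D.
\]
In polar coordinates $(d,\theta)$ about $z'$ we have $|\pa_\theta W|\lesssim\sinh d$ and $|\pa_\theta^2W|\lesssim\sinh d\cosh d$. Integrating in $d$ gives
\begin{equation}\label{e:D}
\pa_dD=W,\qquad|\nabla_zD|\lesssim1,\qquad|\Delta_zD|\lesssim1+1/d.
\end{equation}
In particular $D$ is Lipschitz in each endpoint.

The Green function of $\Delta-\frac14-\lambda^2$ on $\HH$ is
\[
G(d)=e^{i\lambda d}G_0(d),\qquad G_0(d)=\frac1{4\pi}\int_0^\infty\frac{e^{i\lambda v}\,dv}{\sqrt{\sinh(v/2)\sinh(d+v/2)}}.
\]
Split the integral at $v=h$ and integrate by parts on $v>h$. For $\lambda$ in \eqref{e:box} this gives
\begin{equation}\label{e:G}
|G_0|+\min(1,d)|G_0'|\lesssim h^{1/2}(\sinh d)^{-1/2}.
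\end{equation}
For $d\ge1$ we also have
\begin{equation}\label{e:G2}
G_0(d)=c(\lambda)e^{-d/2}+O(e^{-5d/2}),\qquad|c(\lambda)|\lesssim h^{1/2}.
\end{equation}

\section{Proof of main theorem}\label{s:proof}

Let $\rho=\log y-2T$. Take $\chi_1\in C^\infty(\R;[0,1])$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$, and let $\chi_0=1-\chi_1$. We regard these as functions of $\rho$, and put $\tilde\chi_1=\chi_1(\rho-2)$ and $\tilde\chi_0=\chi_0(\rho+2)$.

The model near infinity, $R_0(\lambda)$, is a right inverse of $\Delta-\frac14-\lambda^2$ on $\{\rho>-1\}$, defined in \S\ref{s:inf}. For the other model, fix $\varphi\in C^\infty(\R)$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\tau=NT$, with $N$ given by Lemma \ref{l:cancel} below. Let $R_1(\lambda)$ be the operator on $X$ with kernel $\sum_{\gamma\in\Gamma}k(z,\gamma z')$, where
\[
k=G(d)\,e^{-\kappa D}\varphi(d-\tau).
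\]
By \eqref{e:D} and \eqref{e:G}, the leading terms containing $W$ cancel when $P-\lambda^2$ is applied in $z$:
\begin{equation}\label{e:Pk}
(P-\lambda^2)k=\delta_{z'}-2i\lambda\,G(d)e^{-\kappa D}\varphi'(d-\tau)+k_1,
\end{equation}
where $k_1$ is supported in $\{d\le\tau+1\}$ and
\[
|k_1|\lesssim h^{1/2}(\sinh d)^{-1/2}(1+1/d)\,e^{\beta d-\kappa D}.
\]

On $\mathcal H=L^2(\{\rho\le5\})$ define
\[
F=\tilde\chi_0R_0(\lambda)\chi_0+\tilde\chi_1R_1(\lambda)\chi_1.
\]
Then
\[
(P-\lambda^2)F=\Id+A_0+A_1+E,\qquad A_j=[\Delta,\tilde\chi_j]R_j(\lambda)\chi_j,
\]
where $E$ comes from the last two terms of \eqref{e:Pk}, with $\tilde\chi_1$ on the left and $\chi_1$ on the right. The operators $A_0,A_1,E$ map $\mathcal H$ to itself. The range of $A_0$ consists of functions supported where $\chi_0=0$, and that of $A_1$ of functions supported where $\chi_1=0$. Hence
\begin{equation}\label{e:nil}
A_0^2=A_1^2=EA_1=0.
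\end{equation}
Neither $A_0$ nor $A_1$ is small. What we need about them and about $E$ is contained in three lemmas. In the first two, $y(z),y(z')\lesssim t^2$ and $d=d(z,\gamma z')$.

\begin{lem}\label{l:abs}
There is a compact set $K_0$ such that, if $W=1$ on $K_0$ and $\kappa_0$ is large depending on $\beta$, then for each fixed $C$
\[
\sum_{\gamma:\,d\le CT}\mu(z,\gamma z')\lessapprox\big(y(z)y(z')\big)^{1/2}.
\]
\end{lem}

\begin{lem}\label{l:cancel}
There is $N\ge1$ such that, for all small $\beta$, and with $W$ and $\kappa_0$ as in Lemma \ref{l:abs},
\[
\Big|\sum_\gamma e^{S(z,\gamma z')}\varphi'(d-\tau)\Big|\lessapprox h\big(y(z)y(z')\big)^{1/2}.
\]
\end{lem}

\begin{lem}\label{l:return}
We have $\|1_{\rho\le5}\tilde\chi_0R_0(\lambda)\chi_0\|\lesssim h$, $\|A_0\|\lesssim1$ and $\|A_0A_1\|\lessapprox h^{1/2}$.
\end{lem}

We first deduce Theorem \ref{t:main}. The kernel $(y(z)y(z'))^{1/2}$ has Hilbert--Schmidt norm $O(T)$ on $\mathcal H$. The terms with $d\le1$ in $k$ and $k_1$ have $L^1(\HH)$ norm $O(h^{1/2})$, so by Schur's test they contribute $O(h^{1/2})$ to operator norms. Lemma \ref{l:abs} and \eqref{e:G} therefore give
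\begin{equation}\label{e:A1}
\|\tilde\chi_1R_1(\lambda)\chi_1\|\lessapprox h^{1/2},\qquad\|A_1\|\lessapprox h^{-1/2},
\end{equation}
where we used that $d\ge1$ on the support of the kernel of $A_1$. In the same way $k_1$ contributes $\lessapprox h^{1/2}$ to $\|E\|$. By \eqref{e:G2} and Lemma \ref{l:cancel}, the other term in \eqref{e:Pk} contributes $\lessapprox h^{-1}h^{1/2}h$. Thus $\|E\|\lessapprox h^{1/2}$.

Now we iterate as in \cite[\S3]{DV}. By \eqref{e:nil},
\[
(P-\lambda^2)F(\Id-A_1)(\Id-A_0)=\Id+(E-A_0A_1)(\Id-A_0).
\]
By Lemma \ref{l:return} the last term has norm $\lessapprox h^{1/2}$. It is therefore $o(1)$ once $\beta$ is small, and the right side is invertible on $\mathcal H$. When $\im\lambda>0$, $F$ maps into the domain of $\Delta$, so on $\mathcal H$
\[
R(\lambda)=F(\Id-A_1)(\Id-A_0)\big(\Id+(E-A_0A_1)(\Id-A_0)\big)^{-1}.
\]
After multiplication by $1_{y\le t^2}$, the right side is holomorphic in \eqref{e:box}. By \eqref{e:A1} and Lemma \ref{l:return} its norm is $\lessapprox1$. This proves Theorem \ref{t:main}, given the three lemmas.

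\section{Model operator near infinity}\label{s:inf}

In this section we define $R_0(\lambda)$ and prove Lemma \ref{l:return}. The cusps are treated one at a time. Write a function on $\{\rho>-1\}$ as
\[
g=y^{1/2}g_0(\rho)+g^\perp,\qquad\int_0^1g^\perp\,dx=0.
\]
On the zeroth mode, $\Delta-\frac14$ acts as $-\pa_\rho^2$ on $L^2(d\rho)$. There we let $R_0(\lambda)$ have kernel $\frac i{2\lambda}e^{i\lambda|\rho-\rho'|}$. On the other modes we use the Dirichlet resolvent. Since $\|\nabla g^\perp\|\gtrsim t^2\|g^\perp\|$, this part is holomorphic in \eqref{e:box}, has norm $O(h^4)$ on $L^2$, and has norm $O(h^2)$ from $L^2$ to $H^1$.

\begin{proof}[Proof of Lemma \ref{l:return}]
The first bound is clear. Since $\rho<\rho'$ on the support of the kernel of $A_0$, for $g\in\mathcal H$ we have
\begin{equation}\label{e:A0}
\|A_0g\|\lesssim\sum_{\text{cusps}}\Big|\int e^{i\lambda\rho}\chi_0g_0\,d\rho\Big|+h^2\|g\|.
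\end{equation}
This gives the second bound.

Now let $g=A_1f$ and $w=(R_1(\lambda)\chi_1f)_0$. The last term of \eqref{e:A0} is harmless by \eqref{e:A1}. The integral is
\[
\int e^{i\lambda\rho}(-2\tilde\chi_1'w'-\tilde\chi_1''w)\,d\rho=-\int e^{i\lambda\rho}\tilde\chi_1'\,(w'-i\lambda w)\,d\rho.
\]
So we must show that $w$ is outgoing, in the sense that $|w'-i\lambda w|\lessapprox h^{1/2}\|f\|$ for $4\le\rho\le5$. It suffices to prove, for such $\rho$ and for $y(z')\le e^3t^2$, that
\begin{equation}\label{e:out}
\Big|\int_0^1\sum_\gamma(y\pa_y-\tfrac12-i\lambda)\,k(x+iy,\gamma z')\,dx\Big|\lessapprox h^{1/2}\big(y\cdot y(z')\big)^{1/2}.
\end{equation}

Put $B(d)=G_0(d)\varphi(d-\tau)$. All the terms have $d\ge1$, so $|B|+|B'|\lesssim h^{1/2}e^{-d/2}$. By Lemma \ref{l:abs}, the only part of the summand which needs attention is
\[
i\lambda(y\pa_yd-1)e^{i\lambda d}B(d)e^{-\kappa D}.
\]
Let $\zeta=\gamma z'$ and $v=\im\zeta$, so that $v\le y/e$. Fix $Y$ with $W=0$ above height $Y$. If $v\ge Y$, then $D=0$. Otherwise the segment from $\zeta$ to $x+iy$ lies on a vertical line or on a circle of radius at least $y$. It passes within $O(1/y)$ of $\re\zeta+iY$ and then stays above height $Y$. In both cases
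\[
D=D_*(\zeta)+O(h^2),
\]
with $D_*$ independent of $x$ and invariant under $\zeta\mapsto\zeta+1$. By Lemma \ref{l:abs} we may replace $D$ by $D_*$.

Unfold the integral to $x\in\R$, summing over cosets of the stabilizer of the cusp, and measure $x$ from $\re\zeta$. From $2\cosh d=(x^2+y^2+v^2)/(yv)$ we find
\[
1-y\pa_yd=m\,y\pa_xd,\qquad m=\frac xy+\frac vx\Big(\frac vy-e^{-d}\Big).
\]
Since $e^{-d}$ is an even function of $x$ which equals $v/y$ at $x=0$, and $v\le y/e$, we have $|m|\lesssim|x|/y$ and $|\pa_xm|\lesssim1/y$. Also $|x\pa_xd|\lesssim1$. Hence
\[
\Big|i\lambda\int_\R(y\pa_yd-1)e^{i\lambda d}B\,dx\Big|=\Big|\int_\R e^{i\lambda d}\,y\pa_x(mB)\,dx\Big|\lesssim h^{1/2}\int_{d\le\tau+1}e^{\beta d-d/2}\,dx.
\]
Multiply by $e^{-\kappa D_*}\asymp e^{-\kappa D}$, fold the integral back, and apply Lemma \ref{l:abs}. This gives \eqref{e:out}.
\end{proof}

\section{Model operator for the trapped set}\label{s:trap}

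In \S\ref{s:code} we code $\Gamma$ by cusp excursions and prove Lemma \ref{l:abs}. In \S\ref{s:long} and \S\ref{s:short} we find a small power saving in each stretch of geodesic of length $O(T)$. In \S\ref{s:mult} we multiply these savings to get Lemma \ref{l:cancel}.

\subsection{Cutting sequences}\label{s:code}

The coding is a version of the classical one for the modular surface \cite{Ser}. Fix an ideal triangulation of $X$ and lift it to $\HH$. Its dual graph is a tree. Choose closed triangles containing $z$ and $z'$. Then $\gamma\in\Gamma$ determines a path in the tree from the triangle of $z$ to that of $\gamma z'$, and different $\gamma$ give different paths.

In each intermediate triangle the path turns about a vertex, which we call the pivot. A \emph{run} is a maximal string of turns about one pivot, and its \emph{digit} is the number of these turns. A \emph{switch} is an edge separating two runs, together with the direction of crossing and the next pivot. The $\Gamma$-orbit of a switch is its \emph{state}. There are finitely many states.

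Each switch has a \emph{frame}. This is the isometry, possibly reversing orientation, which sends the next triangle to $(0,1,\infty)$, the edge to $(0,\infty)$, and the next pivot to $0$. The point $i$ of the frame is the \emph{marked point} of the switch. The marked points form finitely many $\Gamma$-orbits, so they are uniformly discrete.

In the frame, the previous pivot is $\infty$ and the previous triangle is $(-c',0,\infty)$, where $c'\ge c$ for a fixed $c>0$. The part of the path before that triangle, and the part after the next triangle, lie respectively in
\[
H^-=\{\re z\le-c\},\qquad H^+=\{|z-\tfrac12|\le\tfrac12\}.
\]
These half planes have disjoint closures in $\HH\cup\pa\HH$. We use two standard facts of hyperbolic geometry.
\begin{enumerate}
\item[(a)] If $\zeta^\pm$ are within bounded distance of $H^\pm$, then the segment $[\zeta^-,\zeta^+]$ passes within bounded distance of the marked point $o$. Consequently
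\[
d(\zeta^-,\zeta^+)=d(\zeta^-,o)+d(o,\zeta^+)+O(1),\qquad\mu(\zeta^-,\zeta^+)\asymp\mu(\zeta^-,o)\mu(o,\zeta^+).
\]
\item[(b)] A segment passing within bounded distance of $o$ and $o'$ passes within $O(e^{-d(o,o')/2})$ of their midpoint.
\end{enumerate}

In the coordinate $1/\bar z$ the next pivot is at $\infty$. The edges ending there are vertical lines over points $\dots<a_0=0<a_1=1<a_2<\cdots$. For a fixed integer $\nu$ we have $a_{n+\nu}=a_n+\omega$, where translation by $\omega$ belongs to $\Gamma$. Here $a_n$ and $\omega$ depend on the state. Put $b_n=a_{n+1}-a_n$. After a run with digit $n$, the old and new frames are related by
\[
z_{\rm old}=\frac1{a_n+b_n\bar z_{\rm new}},\qquad\text{with matrix}\quad b_n^{-1/2}\begin{pmatrix}0&1\\b_n&a_n\end{pmatrix}.
\]
The new state depends only on the old state and on $n$ modulo $\nu$.

A \emph{word} $w$ is a path from one switch to another, taken modulo $\Gamma$. If $o,o'$ are its first and last marked points, put $\ell(w)=d(o,o')$ and $\mu(w)=\mu(o,o')$. The \emph{midpoint} of $w$ is that of $[o,o']$. Let $M_w$ be the product of the matrices of the runs, so that $\det M_w=\pm1$ and $2\cosh\ell(w)=\|M_w\|^2$ in the Frobenius norm. A single run has $\ell=2\log n+O(1)$. Define $L_w$, $g_w$ and $g_w^*$ by
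\[
L_w(p,q)=(q,1)M_w\binom p1,\qquad M_w\binom p1\propto\binom{g_w(p)}1,\qquad(q,1)M_w\propto(g_w^*(q),1).
\]
For nonempty $w$, the maps $g_w$ and $g_w^*$ send $[0,\infty]$ into a fixed interval $[0,C]$. So the entries of $M_w$, which are nonnegative, are all bounded by a constant times the lower right one. It follows that on $[0,C]$
\begin{equation}\label{e:dist}
L_w\asymp e^{\ell(w)/2},\qquad|\nabla L_w|\lesssim L_w,\qquad|g_w'|\asymp|(g_w^*)'|\asymp e^{-\ell(w)}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:abs}]
In this proof $C$ and $c$ do not depend on $\beta$ or $\kappa$. Consider a path with $j$ switches and digits $n_0,\dots,n_j$. The point $z$ is within $\log y(z)+C$ of the center of its triangle, and likewise for $z'$. Applying (a) at each switch gives
\[
d(z,\gamma z')\ge\sum_{i=0}^j2\log(1+n_i)-\log y(z)-\log y(z')-C(j+1).
\]
Also by (a), the segment contains an arc of length at least $c$ within distance $C$ of each of the $j$ marked points. By discreteness these arcs have bounded overlap. Let $K_0$ be the projection to $X$ of the closed $C$-neighborhood of the marked points. Then $D\ge cj$.

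A bounded number of paths have given digits, so
\[
\sum_\gamma e^{-\beta d}\mu(z,\gamma z')\le\big(y(z)y(z')\big)^{1/2+\beta}\sum_{j\ge0}(C/\beta)^{j+1}e^{-c\kappa j}.
\]
The last series converges if $\kappa_0$ is large depending on $\beta$.
\end{proof}

Applied to marked points, the lemma gives, for each fixed $C$,
\begin{equation}\label{e:words}
\sum_{w:\,\ell(w)\le CT}\mu(w)\lessapprox1.
\end{equation}
For the rest of \S\ref{s:trap} we allow $t/2\le\re\lambda\le2t$, keeping $|\im\lambda|\le\beta$.

\subsection{Long excursions}\label{s:long}

Place a pivot at $\infty$ as above. Changing the digit of its run by a multiple of $\nu$, with the rest of the path fixed, translates the far endpoint by a multiple of $\omega$.

\begin{lem}\label{l:long}
For each $\epsilon>0$ there is $c_\epsilon>0$ with the following property. Let $\zeta,\zeta'$ have bounded real parts and imaginary parts $v,v'\le Y$, where $Y\ge1$ and $W=0$ above height $Y$. If $t^\epsilon\lesssim Z<Z'\le2Z$, then
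\[
\Big|\sum_{Z<j\le Z'}e^{S(\zeta,\zeta'+j\omega)}\Big|\lesssim\Big(h^{c_\epsilon}+\frac{t(v^2+v'^2)}{Z^2}+\frac YZ\Big)\sum_{Z<j\le2Z}\big|e^{S(\zeta,\zeta'+j\omega)}\big|.
\]
If $Z\ge t^2$, then $h^{c_\epsilon}$ can be replaced by $h$.
\end{lem}

\begin{proof}
We may assume that the last two terms in the bracket are small. The formula for $\cosh d$ gives
\[
d(\zeta,\zeta'+j\omega)=2\log(j+\alpha)+d_*+O\big((v^2+v'^2)/j^2\big),
\]
with $\alpha=O(1)$, and with $\alpha$ and $d_*$ independent of $j$. The segment lies on a circle of radius $\gtrsim j$. So it passes within $O(Y/j)$ of $\re\zeta+iY$ and of $\re\zeta'+j\omega+iY$, and $W$ vanishes on the part above height $Y$. By \eqref{e:D} and periodicity, $D=D_*+O(Y/j)$ with $D_*$ independent of $j$.

After partial summation it remains to bound sums of $(j+\alpha)^{2i\re\lambda}$ over subintervals of $(Z,2Z]$. If $Z\ge t^2$, the first derivative test of Kusmin--Landau gives $O(Z/t)$. Otherwise choose an integer $r\ge2$ with $Z^{-3/2}\le tZ^{-r}\le Z^{-1/2}$. Then $r\le2+1/\epsilon$ for large $t$, and van der Corput's $r$th derivative test \cite[Theorem 5.13]{Ti} gives $O(Zh^{c_\epsilon})$.
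\end{proof}

\subsection{Short excursions}\label{s:short}

The main theorem of \cite{OSS} states the following. If $s_j\in(0,1]$ and $s_1+s_2+s_3>1$, there is $\epsilon_1>0$ such that, for large $\Lambda$, probability measures $\nu_j$ on $[-1,1]$ whose $s_j$-energies at scale $1/\Lambda$ are at most $\Lambda^{\epsilon_1}$ satisfy
\[
\Big|\int e^{-2\pi i\xi x_1x_2x_3}\,d\nu_1d\nu_2d\nu_3\Big|\le\Lambda^{-\epsilon_1},\qquad\Lambda\le|\xi|\le2\Lambda.
\]
We take $(s_1,s_2,s_3)=(\frac12,\frac12,\frac1{16})$ and use the following consequence. There is $\epsilon_0\in(0,1)$ such that, for large $\Lambda$, finite measures on $[-1,1]$ with
\begin{equation}\label{e:frost}
\nu_j(I)\le\Lambda^{\epsilon_0}|I|^{s_j}\quad\text{for all intervals $I$ with }|I|\ge1/\Lambda
\end{equation}
satisfy the same estimate with $\Lambda^{-\epsilon_0}$ on the right. Indeed, if some $\nu_j$ has mass at most $\Lambda^{-4\epsilon_0}$, the bound is trivial. Otherwise the normalized measures have energies $O(\Lambda^{5\epsilon_0}\log\Lambda)$, and the theorem applies.

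Now fix
\[
\epsilon=\epsilon_0/60,\qquad n_*=t^\epsilon,\qquad\sigma=T/7.
\]
Starting from a switch, read runs until either a digit exceeds $n_*$ or the word read has $\ell\ge\sigma$. If all its digits are at most $t^4$, we call the resulting word a \emph{block}. A block is \emph{large} if its last digit exceeds $n_*$, and \emph{small} otherwise. In a large block, that digit can be changed freely within $(n_*,t^4]$. By (a),
\begin{equation}\label{e:block}
\begin{aligned}
2\epsilon T-O(1)&\le\ell\le9T&&\text{for all blocks},\\
\sigma&\le\ell\le\sigma+2\log n_*+O(1)&&\text{for small blocks}.
\end{aligned}
\end{equation}

\begin{lem}\label{l:frost}
Let $p\in[0,C]$, and let $I$ be an interval with $|I|\gtrsim e^{-\sigma}$. Then
\[
\sum_{v\text{ small}:\ g_v(p)\in I}\mu(v)\lessapprox n_*^2|I|^{1/2},
\]
and the same holds with $g_v^*$ in place of $g_v$.
\end{lem}

\begin{proof}
By \eqref{e:words} we may assume $|I|\le1$, and we may fix the initial state. Write $v=uv'$, where $u$ is the shortest nonempty prefix with $\ell(u)\ge\min(\sigma,\log(1/|I|))$. Then
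\[
n_*^{-2}|I|\lesssim e^{-\ell(u)}\lesssim|I|.
\]
In the initial frame, the last marked point of $u$ is $M_u\cdot i$. It has imaginary part $\asymp e^{-\ell(u)}$ and real part within $O(|I|)$ of $I$. The unit neighborhood of the region so described has hyperbolic area $O(n_*^2)$, so there are $O(n_*^2)$ possible $u$. Finally, $\mu(v)\lesssim|I|^{1/2}\mu(v')$ by (a), and we sum over $v'$ using \eqref{e:words}.

For $g_v^*$, use suffixes $u$ and the final frame, composed with $z\mapsto-1/z$. There the first marked point of $u$ is $M_u^{T}\cdot i$, and the argument is the same.
\end{proof}

A \emph{buffer} is a word made of $\lceil4/\epsilon\rceil$ blocks, and a \emph{group} is a word made of eight blocks. By \eqref{e:block} and (a), a buffer has $6T\le\ell\le CT$ for large $t$, with $C$ depending only on $\epsilon$.

\begin{lem}\label{l:group}
There is $\beta_0>0$ such that the following holds for all small $\beta$. Fix buffers $w_-$ and $w_+$. For each group $v$ such that $w_-vw_+$ is a word, let $m_\pm$ be the midpoint of $w_\pm$, and let $o_-,o_+$ be the first and last marked points of $v$. Then
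\[
\Big|\sum_ve^{S(m_-,m_+)}\Big|\lessapprox h^{\beta_0}\mu(m_-,o_-)\mu(o_+,m_+).
\]
\end{lem}

By $\Gamma$-invariance, the right side depends only on $w_\pm$.

\begin{proof}
Write $v=v_0\cdots v_7$. For every switch of $v$, the points $m_\pm$ are within bounded distance of $H^\pm$, by convexity. They are at distance at least $3T-O(1)$ from its marked point. By (a),
\begin{equation}\label{e:triv}
|e^{S(m_-,m_+)}|\lessapprox\mu(m_-,o_-)\mu(o_+,m_+)\prod_{j=0}^7\mu(v_j).
\end{equation}
By \eqref{e:words}, this gives the lemma without the factor $h^{\beta_0}$.

\textbf{Step 1.} Consider the groups which contain a large block. Fix everything except the last digit of the first large block, and fix that digit modulo $\nu$. Place its pivot at $\infty$. Then $m_-$ and $m_+$ take the form $\zeta$ and $\zeta'+j\omega$, where $\zeta,\zeta'$ are fixed, have bounded real parts, and have imaginary parts $O(h^3)$. Apply Lemma \ref{l:long} on dyadic ranges, with $Y=O(1)$. Together with \eqref{e:triv}, it gives a saving $h^{c_\epsilon}+h^\epsilon$.

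\textbf{Step 2.} From now on all eight blocks are small. Fix $v_1,v_2,v_5,v_6$, and put $w=v_3v_4$. We separate the dependence on $v_0$, $w$ and $v_7$.

In the frame at $o_+$ write $m_+=p_*+i\eta_+$. In the frame at $o_-$ write $-1/m_-=q_*+i\eta_-$. Then $p_*,q_*\in[0,C]$ and $\eta_\pm=O(h^3)$, and these numbers depend only on $w_\pm$. We have $2\cosh d(m_-,m_+)=\|M_-M_vM_+\|^2$, where
\[
M_+=\eta_+^{-1/2}\begin{pmatrix}\eta_+&p_*\\0&1\end{pmatrix},\qquad M_-=\eta_-^{-1/2}\begin{pmatrix}q_*&1\\-\eta_-&0\end{pmatrix}.
\]
By \eqref{e:dist} it follows that
\[
d(m_-,m_+)=2\log L_v(p_*,q_*)-\log(\eta_-\eta_+)+O(h^3).
\]
Moreover $L_v(p_*,q_*)$ is the product of a function of $v_0$, a function of $v_7$, and $L_w(p,q)$, where
\[
p=g_{v_5v_6}\big(g_{v_7}(p_*)\big),\qquad q=g^*_{v_1v_2}\big(g^*_{v_0}(q_*)\big).
\]
This describes the phase of $e^S$.

For the modulus we use (b). The segment $[m_-,m_+]$ passes within $O(e^{-\sigma})$ of the midpoints of $v_1v_2$ and $v_5v_6$. So $d$ and $D$ each split, with error $O(e^{-\sigma})$, into three terms depending on $v_0$, on $w$ and on $v_7$. Altogether
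\[
e^{S(m_-,m_+)}=c_*\,\alpha_0(v_0)\,\alpha(w)\,\alpha_7(v_7)\,L_w(p,q)^{2i\re\lambda}\big(1+O(e^{-\sigma})\big).
\]
Here $|\alpha_0|\le\mu(v_0)$, $|\alpha|\le\mu(v_3)\mu(v_4)$, $|\alpha_7|\le\mu(v_7)$, and
\[
|c_*|\lessapprox\mu(m_-,o_-)\mu(o_+,m_+)\mu(v_1)\mu(v_2)\mu(v_5)\mu(v_6).
\]
The variables $v_0$, $w$, $v_7$ range independently. It suffices to show that
\[
\Sigma=\sum_{v_0,w,v_7}\alpha_0\,\alpha\,\alpha_7\,L_w(p,q)^{2i\re\lambda}
\]
is bounded by a fixed positive power of $h$.

\textbf{Step 3.} Let $\int$ denote summation over blocks with the weights $\mu$. Each variable has total weight $\lessapprox1$. Apply H\"older's inequality in $w$ and the Cauchy--Schwarz inequality in $v_0$ and in $v_7$. This gives
\[
|\Sigma|^4\lessapprox\int\left(\frac{L_w(p,q)L_w(p',q')}{L_w(p,q')L_w(p',q)}\right)^{2i\re\lambda},
\]
where $p',q'$ come from second copies $v_7',v_0'$, and the sum is over $w,v_0,v_0',v_7,v_7'$. The fraction equals
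\begin{equation}\label{e:cross}
1+\frac{\det M_w\,(p-p')(q-q')}{L_w(p,q')L_w(p',q)}.
\end{equation}
By \eqref{e:dist}, $p$ and $p'$ are within $O(e^{-2\sigma})$ of $p_0=g_{v_5v_6}(0)$. Likewise $q$ and $q'$ are within $O(e^{-2\sigma})$ of $q_0=g^*_{v_1v_2}(0)$. Put
\[
z_w=\det M_w\cdot L_w(p_0,q_0)^{-2},\qquad\text{so that}\quad n_*^{-4}\lesssim e^{2\sigma}|z_w|\lesssim1.
\]
The logarithm of \eqref{e:cross} is $z_w(p-p')(q-q')+O(e^{-8\sigma})$. Since $t=e^{7\sigma}$, we obtain
\[
|\Sigma|^4\lessapprox\Big|\int e^{-2\pi i\xi x_1x_2x_3}\,d\nu_1d\nu_2d\nu_3\Big|+e^{-\sigma},\qquad\Lambda:=|\xi|\asymp e^\sigma.
\]
Here $\nu_1,\nu_2,\nu_3$ are the weighted distributions of $ce^{2\sigma}(p-p')$, $ce^{2\sigma}(q-q')$ and $ce^{2\sigma}z_w$. The constant $c$ is chosen so that they are supported in $[-1,1]$.

\textbf{Step 4.} It remains to check \eqref{e:frost}. Let $|I|\ge1/\Lambda$. By \eqref{e:dist} and \eqref{e:block}, $|g'_{v_5v_6}|\gtrsim n_*^{-4}e^{-2\sigma}$. So for fixed $v_7'$, the condition $ce^{2\sigma}(p-p')\in I$ confines $g_{v_7}(p_*)$ to an interval of length $O(n_*^4|I|)$. Lemma \ref{l:frost} gives $\nu_1(I)\lessapprox n_*^4|I|^{1/2}$. The same bound holds for $\nu_2$.

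For $\nu_3$, fix the sign of $z_w$ and the state between $v_3$ and $v_4$. The condition $ce^{2\sigma}z_w\in I$ confines $\log L_w(p_0,q_0)$ to an interval of length $\delta\asymp n_*^4|I|$. Let $\mathcal E$ be the set of pairs $(v_3,v_4)$ for which it lies in that interval. Up to factors depending on only one of the two blocks, $L_w(p_0,q_0)$ equals
\[
1+\tilde p\tilde q,\qquad\tilde p=g_{v_4}(p_0),\quad\tilde q=g^*_{v_3}(q_0).
\]
By two applications of the Cauchy--Schwarz inequality, the fourth power of the weight of $\mathcal E$ is $\lessapprox$ the weight of the quadruples $(v_3,v_3',v_4,v_4')$ all four of whose pairs lie in $\mathcal E$. For such a quadruple,
\[
\log\Big(1+\frac{(\tilde p-\tilde p')(\tilde q-\tilde q')}{(1+\tilde p\tilde q')(1+\tilde p'\tilde q)}\Big)=\log\frac{(1+\tilde p\tilde q)(1+\tilde p'\tilde q')}{(1+\tilde p\tilde q')(1+\tilde p'\tilde q)}=O(\delta).
\]
So one of $|\tilde p-\tilde p'|$ and $|\tilde q-\tilde q'|$ is $O(\delta^{1/2})$. By Lemma \ref{l:frost} these quadruples have weight $\lessapprox n_*^2\delta^{1/4}$. Hence $\nu_3(I)\lessapprox n_*|I|^{1/16}$.

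Since $n_*^4=t^{\epsilon_0/15}$ and $\Lambda^{\epsilon_0}\asymp t^{\epsilon_0/7}$, condition \eqref{e:frost} holds when $\beta$ and $h$ are small. Therefore $|\Sigma|\lessapprox h^{\epsilon_0/28}$. The lemma follows, with $\beta_0=\min(c_\epsilon,\epsilon,\epsilon_0/28)$.
\end{proof}

\subsection{Multiplying the savings}\label{s:mult}

\begin{proof}[Proof of Lemma \ref{l:cancel}]
Put
\[
J=\lceil1/\beta_0\rceil,\qquad M=(J+1)\lceil4/\epsilon\rceil+8J,\qquad N=9M+25.
\]
These numbers do not depend on $\beta$ or $\kappa_0$.

First consider the paths with some digit greater than $t^4$, counting the first and last runs too. Fix everything except the first such digit, and fix that digit modulo $\nu$. With its pivot at $\infty$, the endpoints are $\zeta$ and $\zeta'+j\omega$. Here $\zeta,\zeta'$ have bounded real parts and imaginary parts $O(t^2)$. Lemma \ref{l:long}, with $Y\asymp t^2$ and $Z\gtrsim t^4$, saves a factor $h$. The function $\varphi'(d-\tau)$ has bounded variation in $j$, and is supported in a bounded number of dyadic ranges, on which $d\le\tau+O(1)$. So partial summation and Lemma \ref{l:abs} give the required bound for these paths.

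In each remaining path, the first and last runs account for distance at most $11T$ apiece. If $\varphi'(d-\tau)\ne0$, then by \eqref{e:block} and (a) the first switch is followed by at least $M$ blocks. So the path decomposes uniquely as
\[
\text{head},\quad w_0\,v^1\,w_1\,v^2\cdots v^J\,w_J,\quad\text{tail},
\]
where the head is the first run, the $w_j$ are buffers and the $v^j$ are groups. Conversely, any such pieces with matching states, and with digits at most $t^4$, form one of the remaining paths. Let $o$ be the first marked point of $w_0$, and $o'$ the last marked point of $w_J$. We may restrict to tails with $d(o',\gamma z')\le\tau+O(1)$, since otherwise $\varphi'(d-\tau)=0$. All the paths now under consideration have length at most a fixed multiple of $T$.

Write $\varphi'(d-\tau)$ as a Fourier integral of the functions $e^{i\xi d}$. By rapid decay and Lemma \ref{l:abs}, the range $|\xi|\ge t/4$ is negligible. For other $\xi$, the exponential merely replaces $\lambda$ by $\lambda+\xi$. So it suffices to bound the sum of $e^{S(z,\gamma z')}$ over our family of paths, uniformly for $t/2\le\re\lambda\le2t$.

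Let $m_j$ be the midpoint of $w_j$. By (a) and (b), the segment $[z,\gamma z']$ passes within $O(h^3)$ of $m_0,\dots,m_J$, in that order. Since $S$ is additive along geodesics and Lipschitz with constant $O(t)$,
\[
e^{S(z,\gamma z')}=e^{S(z,m_0)}\prod_{j=1}^Je^{S(m_{j-1},m_j)}\cdot e^{S(m_J,\gamma z')}\big(1+O(h^2)\big).
\]
The error is acceptable by Lemma \ref{l:abs}. With the head, the tail and the buffers fixed, the $j$th factor in the product depends only on $v^j$, and the groups range independently. Apply Lemma \ref{l:group} to each factor. The sum is
\[
\lessapprox h^{J\beta_0}\sum\mu(z,o)\prod_{j=0}^J\mu(w_j)\cdot\mu(o',\gamma z'),
\]
where the remaining sum is over heads, buffers and tails. By Lemma \ref{l:abs} and \eqref{e:words}, this is $\lessapprox h\,(y(z)y(z'))^{1/2}$.
\end{proof}

\section{Applications}\label{s:apps}

We begin with the second half of Theorem \ref{t:intro}. Fix $W$ as in Theorem \ref{t:main}, and let $K=\supp W$.

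\begin{proof}[Proof of \eqref{e:control}]
Let $\|u\|=1$. For complex $\kappa$ put
\[
H_\kappa=\frac{\Delta-\frac14-t^2}{2t}-i\kappa W,\qquad u_\kappa(r)=e^{-irH_\kappa}u.
\]
For $\re\kappa\ge0$ and $r\ge0$, the operator $e^{-irH_\kappa}$ is a contraction and depends holomorphically on $\kappa$. Let $r_0=8T/\beta$, and let $\psi$ be the Gaussian probability density with mean $r_0$ and variance $8T$. Then
\[
\Phi(\kappa)=\int_0^\infty\psi(r)\langle u_\kappa(r),u\rangle\,dr
\]
is holomorphic and bounded by $1$ for $\re\kappa>0$.

\textbf{Step 1.} We show that $\Phi$ is small on $[\kappa_0,2\kappa_0]$. We have
\[
\Phi(\kappa)=\frac1{2\pi i}\int_{\im\zeta=1/T}e^{-ir_0\zeta-4T\zeta^2}\big\langle(H_\kappa-\zeta)^{-1}u,u\big\rangle\,d\zeta.
\]
The part with $|\re\zeta|\ge1$ is $O(Th^4)$. For the rest, note that $(H_\kappa-\zeta)^{-1}=2tR(\lambda)$ with $\lambda^2=t^2+2t\zeta$. Since $u$ is supported in $\{y\le t^2\}$, Theorem \ref{t:main} shows that the inner product continues to $|\re\zeta|\le1$, $|\im\zeta|\le\beta/2$, and is $O(h^{-2})$ there. Push this part of the contour down to $\im\zeta=-\beta/2$. On the three new sides the exponential is $O(h^3)$. Hence $|\Phi|\le h^{1/2}$ on $[\kappa_0,2\kappa_0]$ for small $h$.

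Consider the harmonic measure of the slit $[\kappa_0,2\kappa_0]$ in the slit right half plane. By Hopf's lemma it is at least $c\kappa/\kappa_0$ at each real point $\kappa\in(0,\kappa_0]$. Since $\log|\Phi|$ is subharmonic and nonpositive,
\begin{equation}\label{e:upper}
\log|\Phi(\kappa)|\le-\frac{cT\kappa}{2\kappa_0},\qquad0<\kappa\le\kappa_0.
\end{equation}

\textbf{Step 2.} We bound $\Phi$ from below. Put
\[
\Theta=\|W^{1/2}u\|+2r_0\|H_0u\|.
\]
Our goal is $\Theta\gtrsim1$, so assume $\Theta\le1/8$. For $|r|\le2r_0$ we have $\|u_0(r)-u\|\le\Theta$ and $\|W^{1/2}u_0(r)\|\le\Theta$. For real $\kappa>0$, the dissipation identity gives
\[
2\kappa\int_0^\infty\|W^{1/2}u_\kappa(r)\|^2\,dr\le1.
\]
So, for $0\le r\le2r_0$, Duhamel's formula and the Cauchy--Schwarz inequality give
\[
|\langle u_\kappa(r)-u_0(r),u\rangle|=\kappa\Big|\int_0^r\langle Wu_\kappa(r'),u_0(r'-r)\rangle\,dr'\Big|\le(\kappa r_0)^{1/2}\Theta.
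\]
The mass of $\psi$ outside $[0,2r_0]$ is $o(1)$. Therefore $|\Phi(\kappa)|\ge1/2$ at
\[
\kappa=\min\big(\kappa_0,\,(16r_0\Theta^2)^{-1}\big).
\]
By \eqref{e:upper}, this value of $\kappa$ is $O(1/T)$. For large $t$ it must then be the second entry of the minimum, so $r_0\Theta^2\gtrsim T$. Thus $\Theta\gtrsim1$, which is \eqref{e:control}.
\end{proof}

\begin{rem}
Let $u=y^{1/2+it}f(T^{-1}\log y)$ in one cusp, with $0\ne f\in C_0^\infty((1,2))$. Then $u=0$ on $K$, while $\|u\|\asymp T^{1/2}$ and $\|(\Delta-\frac14-t^2)u\|\asymp tT^{-1/2}$. So the factor $\log t/t$ in \eqref{e:control} is optimal.
\end{rem}

We now allow cone points again. By a \emph{resonant state} at $s$ we mean a solution of $\Delta u=s(1-s)u$ which in each cusp is the sum of a multiple of $y^{1-s}$ and an $L^2$ function $u^\perp$ with no zeroth mode. Cusp forms are included.

\begin{cor}\label{c:res}
There are $c,C>0$ such that, if $u$ is a resonant state at $s=\frac12-\delta+it$ with $t\ge C$ and $0\le\delta\le c/\log t$, then
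\[
\int_{y\le t}|u|^2\le C\int_K|u|^2.
\]
\end{cor}

\begin{proof}
Normalize so that $\int_{y\le t}|u|^2=1$. On $\{y\ge t/4\}$, functions with no zeroth mode satisfy $\|\nabla v\|^2\ge2t^2\|v\|^2$. For a cutoff $\theta(y)$ supported there and equal to $1$ for $y\ge t$, we have
\[
\|\nabla(\theta u^\perp)\|^2=\re\big(s(1-s)\big)\|\theta u^\perp\|^2+\big\||\nabla\theta|\,u^\perp\big\|^2.
\]
Hence $\|\nabla(\theta u^\perp)\|+t\|\theta u^\perp\|\lesssim\||\nabla\theta|\,u^\perp\|$. Iterating with nested cutoffs gives
\begin{equation}\label{e:ell}
\|u^\perp\|_{H^1(y\ge t)}\lesssim t^{-10}.
\end{equation}

Let $b$ be the vector of coefficients of $y^{1-s}$. Note that $y^\delta\asymp1$ for $y\le t^2$. Pair the equation with $u$ times a cutoff which falls from $1$ to $0$ on $t\le y\le et$, and take imaginary parts. Since $\im(s(1-s))=2\delta t$, we get
\[
t|b|^2\lesssim\delta t(1+|b|^2)+t^{-10},\qquad\text{so}\qquad|b|^2\lesssim\delta+t^{-10}.
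\]

Apply \eqref{e:control} to $\chi u$, where $\chi=\chi_1(1+T^{-1}\log y)$ equals $1$ for $y\le t$ and $0$ for $y\ge t^2$. We have $1\le\|\chi u\|\lesssim1$, and by \eqref{e:ell}
\[
\frac Tt\big\|(\Delta-\tfrac14-t^2)(\chi u)\big\|\lesssim\delta T+T^{1/2}|b|+o(1).
\]
If $c$ is small and $t$ is large, this term can be absorbed.
\end{proof}

For a cusp form of large eigenvalue, Corollary \ref{c:res} and \eqref{e:ell} give \eqref{e:mass}. The remaining $L^2$ eigenfunctions lie in finitely many finite dimensional eigenspaces \cite{Iw}, and on each of these \eqref{e:mass} follows from real analyticity. This completes the proof of Theorem \ref{t:intro}.

Corollary \ref{c:res} covers most of the spectrum of every surface. Indeed, by results of Selberg \cite{Sel}, the number of cusp forms and resonances with $|t|\le t_1$ grows like $t_1^2$, while the sum of the corresponding $\delta$ is $O(t_1\log t_1)$. So the hypothesis fails for only $O(t_1\log^2t_1)$ of them.

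The same cutoff applies to the Eisenstein series $\mathcal E_j(z,\frac12+it)$. Their constant terms have coefficients bounded by $1$, because the scattering matrix is unitary. Using this in place of the bound on $b$, and taking $\delta=0$, we obtain our last result.

\begin{cor}
For each cusp $j$ and all large $t$,
\[
\int_{y\le t}|\mathcal E_j(z,\tfrac12+it)|^2\le C\int_K|\mathcal E_j(z,\tfrac12+it)|^2+C\log t.
\]
\end{cor}

Thus, whenever the truncated norm of an Eisenstein series is much larger than that of its constant term, a fixed share of that norm lies in $K$.

\end{document}
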